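\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathcal A}
\newcommand{\Ab}{\mathbb A}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Sp}{\mathbf S^{n-1}}
\newcommand{\pr}{\mathbf p}
\newcommand{\BV}{\mathrm{BV}}
\newcommand{\BD}{\mathrm{BD}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\mres}{\mathbin{\llcorner}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\im}{Im}

\title{Slicing in $p$-variation for all complex-elliptic operators}
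\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{49Q20, 26B30, 26A45}
\keywords{bounded $\A$-variation, bounded deformation, complex-ellipticity, fine properties, $p$-variation, slicing}

\begin{document}

\begin{abstract}
We study the restrictions to lines of functions with bounded $\A$-variation. Their total variation can be estimated only for special directions and coordinates, and for many operators there are none. We show that this obstruction disappears when total variation is replaced by $p$-variation, for any $p>1$. If $\A$ is complex-elliptic then, in every direction, almost every section of $u$ has finite $p$-variation, and the integral of these $p$-variations is bounded by the mass of $\A u$. Among first-order operators this estimate characterizes complex-ellipticity. It follows from an approximation theorem: $\BV$ is dense in $\BV^\A$ for the slicing norm, at an arbitrarily small polynomial cost. We deduce a one-dimensional structure theorem for complex-elliptic operators of any order, with no mixing condition.
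\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $n\ge2$ and let $V,W$ be finite-dimensional euclidean spaces. Consider a first-order operator with constant coefficients, together with its symbol,
\[
\A u=\sum_{j=1}^nA_j\partial_ju,\qquad \Ab(\zeta)=\sum_{j=1}^n\zeta_jA_j,\qquad A_j\in\mathrm{Lin}(V;W).
\]
The space $\BV^\A(\R^n)$ consists of the maps $u\in L^1(\R^n;V)$ for which $\A u$ is a finite measure. Its norm is $\|u\|_{\BV^\A}=\|u\|_{L^1}+|\A u|(\R^n)$. The aim of this article is to determine for which $\A$ these maps behave on almost every line as $\BV$-functions do.

We first recall what is known. For $u\in\BV(\R^n;V)$ and a direction $\xi$, almost every section $t\mapsto u(y+t\xi)$ has bounded variation. It is discontinuous exactly where the line meets the jump set of $u$; see \cite[Section 3.11]{AFP}. For functions of bounded deformation, \textsc{Bellettini \& Coscia} \cite{BC} and \textsc{Ambrosio, Coscia \& Dal Maso} \cite{ACD} developed a slicing theory for the longitudinal coordinate $\langle\xi,u\rangle$. \textsc{Arroyo-Rabasa} \cite{AR1} identified the elliptic operators for which a theory of this kind exists. They are those that satisfy the mixing condition
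\begin{equation}\label{eq:mix}
\bigcap_{\dim\pi=n-1}\operatorname{span}\{\im\Ab(\zeta):\zeta\in\pi\}=\{0\}.
\end{equation}
This condition provides enough pairs $(\xi,e)$ for which $\partial_\xi\langle e,u\rangle$ is a coordinate of $\A u$. For any other pair, \textsc{Ornstein}'s non-inequality \cite{Or,KK} rules out an estimate for the total variation of the sections. So the theory does not reach the transversal coordinates of a $\BD$-function. It reaches no coordinate at all when $\A$ is the trace-free symmetric gradient.

Other parts of the $\BV$-theory are known under a weaker hypothesis. The operator $\A$ is \emph{complex-elliptic} if $\Ab(\zeta)$ is injective on $\C\otimes V$ for every non-zero $\zeta\in\C^n$. For such operators one has boundary traces \cite{BDG}, one-sided limits on rectifiable sets \cite{AS}, and codimension-one estimates for $\A u$ \cite{AR2}.

We prove that slicing also holds in this generality, for all coordinates and all directions, if the variation exponent is raised by any positive amount. For complex-elliptic $\A$, every $p>1$ and every $\xi\in\Sp$,
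\begin{equation}\label{eq:main}
\int_{\xi^\perp}\Var_p\big(t\mapsto u(y+t\xi)\big)\dd\Hc^{n-1}(y)\le C\,|\A u|(\R^n).
\end{equation}
Conversely, \eqref{eq:main} forces $\A$ to be complex-elliptic. For $p=1$ it holds only when $\A$ is equivalent to the gradient. Moreover, on almost every line the section is discontinuous exactly on $J_u$, and its one-sided limits are those of $u$.

These statements come from approximating $u$ by $\BV$-functions in the norm given by the left-hand side of \eqref{eq:main}. Some change of norm is needed: \textsc{Lahti \& Nguyen} \cite{LN} have shown that $\BV$ is not dense in $\BD$ for the norm of $\BD$.

The proof has three parts. Call a cube \emph{flat} if the polar of $\A u$ is almost constant near it.
\begin{enumerate}
\item On a flat cube we write $u$ as a $\BV$-function plus errors on smaller cubes. Most of the mass of the errors has much smaller $(n-1)$-dimensional density.
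\item We iterate this decomposition. The $\BV$-norms grow, but the amplitudes decay faster, so the series converges in $p$-variation.
\item The remaining cubes can be summed if $\A u$ has no oscillations at much finer scales. Ekeland's principle reduces the problem to that case.
\end{enumerate}

Several ingredients have earlier sources. The distinction between flat and non-flat cubes is due to \textsc{Ayoush, Stolyarov \& Wojciechowski} \cite{ASW}; see also \textsc{Stolyarov} \cite{St}. Lemma~\ref{lem:proj} is a quantitative form of the projection argument of \cite{ADHR}, and it uses the positivity argument of \textsc{De Philippis \& Rindler} \cite{DPR}. The link between projections and mass in cones is familiar from \cite{MO,CT}. Counting scales by telescoping an integral over lines is in the spirit of \textsc{Cheeger, Kleiner \& Naor} \cite{CKN}. The $\BV$-approximants resemble those used for bounded harmonic functions \cite[Chapter VIII]{Ga}.

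\section{Statement of the main results}

\subsection{Slicing of first-order operators}
For $\xi\in\Sp$ let $\pi_\xi=\xi^\perp$, and let $\pr_\xi$ be the orthogonal projection onto $\pi_\xi$. For $y\in\pi_\xi$ write
\[
u_y^\xi(t)=u(y+t\xi),\qquad E_y^\xi=\{t\in\R:y+t\xi\in E\}.
\]
Integrals over $\pi_\xi$ are taken with respect to $\Hc^{n-1}$. The essential $p$-variation of $g\in L^1_{\rm loc}(\R;V)$ is
\[
\Var_p(g)=\sup\Big(\sum_i|g(t_{i+1})-g(t_i)|^p\Big)^{1/p},
\]
where the supremum is over finite increasing sequences of Lebesgue points. If it is finite, then $g$ has a representative with one-sided limits $g(t\pm)$ at every point. We set
\[
[u]_p=\sup_{\xi\in\Sp}\int_{\pi_\xi}\Var_p(u_y^\xi)\dd y .
\]

\begin{theorem}[Slicing]\label{thm:slice}
Let $\A$ be a first-order operator and let $1<p<\infty$. The following are equivalent:
\begin{enumerate}
\item $\A$ is complex-elliptic;
\item there is a constant $C$ such that $[u]_p\le C|\A u|(\R^n)$ for all $u\in\BV^\A(\R^n)$.
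\end{enumerate}
\end{theorem}

\begin{theorem}[Approximation]\label{thm:approx}
Let $\A$ be a first-order complex-elliptic operator, let $1<p<\infty$ and let $\sigma>0$. There is $C=C(\A,p,\sigma)$ with the following property. For every $u\in\BV^\A(\R^n)$ and $t\ge1$ there is $v\in\BV(\R^n;V)$ with
\[
\|v\|_{\BV}\le C\,t^{\sigma}\|u\|_{\BV^\A},\qquad [u-v]_p\le C\,t^{-1}\|u\|_{\BV^\A}.
\]
\end{theorem}

\subsection{Structural and fine properties}
As in \cite[Section 3.6]{AFP}, $S_u$ is the set of points that are not Lebesgue points of $u$, and $\tilde u$ is the approximate limit off $S_u$. The approximate jump set is $J_u\subset S_u$, with triple $(u^+,u^-,\nu_u)$.

\begin{theorem}[Sectional structure theorem]\label{thm:struct}
Let $\A$ be a first-order complex-elliptic operator, let $u\in\BV^\A(\R^n)$ and let $\xi\in\Sp$. For almost every $y\in\pi_\xi$:
\begin{enumerate}
\item[(i)] $(S_u)_y^\xi=(J_u)_y^\xi=\{t:u_y^\xi(t+)\ne u_y^\xi(t-)\}$.
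\item[(ii)] If $x=y+t\xi\notin J_u$, then $u_y^\xi(t\pm)=\tilde u(x)$. If $x\in J_u$, then $\nu_u(x)$ can be oriented so that $\langle\nu_u(x),\xi\rangle>0$, and then $u_y^\xi(t\pm)=u^\pm(x)$.
\end{enumerate}
Moreover, $D^ju_y^\xi:=\sum_t\big(u_y^\xi(t+)-u_y^\xi(t-)\big)\delta_t$ is a finite measure for almost every $y$, and
\begin{equation}\label{eq:jump}
\int_{\pi_\xi}D^ju_y^\xi\dd y=(u^+-u^-)\langle\nu_u,\xi\rangle\,\Hc^{n-1}\mres J_u .
\end{equation}
\end{theorem}

One by-product is the following property. It is proved in \cite{AR1} under \eqref{eq:mix}, and it is conjectured in \cite{AS}, with $v=u$, for complex-elliptic operators.

\begin{corollary}\label{cor:fine}
If $\A$ is as in Theorem~\ref{thm:struct}, then $|\A v|(S_u\setminus J_u)=0$ for all $u,v\in\BV^\A(\R^n)$.
\end{corollary}

\subsection{Statements for higher-order operators}
A homogeneous operator of order $k$ is complex-elliptic if its symbol $\Ab^k(\zeta)$ is injective for every non-zero $\zeta\in\C^n$.

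\begin{theorem}\label{thm:k}
Let $\A$ be complex-elliptic of order $k$. Let $u\in W^{k-1,1}(\R^n;V)$ be such that $\A u$ is a finite measure, and let $U=\nabla^{k-1}u$. Then $[U]_p\le C(\A,p)|\A u|(\R^n)$ for every $p>1$. The conclusions of Theorems~\ref{thm:approx} and~\ref{thm:struct} hold for $U$, with $\|U\|_{L^1}+|\A u|(\R^n)$ in place of $\|u\|_{\BV^\A}$.
\end{theorem}

\begin{remark}
For first-order complex-elliptic $\A$ and a bounded Lipschitz domain $\Omega$, extension by zero maps $\BV^\A(\Omega)$ boundedly into $\BV^\A(\R^n)$ \cite{BDG}. So Theorems~\ref{thm:approx} and~\ref{thm:struct} also apply on $\Omega$. Lines may be replaced by curves; see Section~\ref{sec:curves}.
\end{remark}

\section{Preliminaries}

Balls $B_r(x)$ are closed. Dyadic cubes are half-open, $\ell(Q)$ is the side of $Q$, and $LQ$ is the concentric cube of side $L\ell(Q)$. We write $\|\nu\|$ for the total mass of a measure.

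\subsection{One-dimensional sections}
The $p$-variation decreases with $p$. It equals the supremum of the $p$-variations of the mollifications. Hence it is lower semicontinuous in $L^1_{\rm loc}(\R)$, and $y\mapsto\Var_p(u_y^\xi)$ is measurable.

\begin{lemma}\label{lem:X}
The seminorm $[\,\cdot\,]_p$ has the following properties.
\begin{enumerate}
\item[(a)] $[v]_p\le\|Dv\|$.
\item[(b)] If $v$ vanishes outside a cube of side $\ell$, then $[v]_p^p\le C\ell^{(n-1)(p-1)}\|D(|v|^{p-1}v)\|$.
\item[(c)] If $w\in L^1$ and $\chi$ is a translate of a dilate of a fixed test function, then $[\chi w]_p\le C[w]_p$.
\item[(d)] It is lower semicontinuous in $L^1_{\rm loc}(\R^n)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from the slicing of $\BV$. For (b), the inequality $|a-b|^p\le C\big||a|^{p-1}a-|b|^{p-1}b\big|$ gives $\Var_p(g)^p\le C\Var_1(|g|^{p-1}g)$. Integrate this in $y$ and use H\"older's inequality on the projection of the cube. For (c), use $\|g\|_\infty\le\Var_p(g)$ for $g\in L^1(\R)$, and note that $\chi$ has uniformly bounded variation on lines. Part (d) follows from Fatou's lemma.
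\end{proof}

We shall use the inequality of \textsc{Meyers \& Ziemer} \cite{MZ}: if $\nu\ge0$ and $\nu(B_r(x))\le r^{n-1}$ for all balls, then $\int g^*\dd\nu\le C\|Dg\|$ for all non-negative $g\in\BV(\R^n)$. Here $g^*$ is the precise representative.

\begin{lemma}\label{lem:morrey}
Let $1<p\le2$ and let $Q$ be the open unit cube. Let $v$ be polynomial on each cube of a finite partition of $Q$, and zero outside $Q$. Suppose that $\int_Q|v|\le1$ and that $|Dv|(Q\cap B_r(x))\le r^{n-1}$ for all balls. Then $\|Dv\|+\|D(|v|^{p-1}v)\|\le C$.
\end{lemma}

\begin{proof}
The trace inequality on $Q$ gives $\|Dv\|\le C$. Put $w=|v|^{p-1}v$ and $\nu=|Dv|\mres Q$. As $p\le2$, we have $|Dw|\le C(1+|v|^*)\nu$ in $Q$. The Meyers--Ziemer inequality then gives $|Dw|(Q)\le C$. Since $|w|\le4$ on half of $Q$, the Poincar\'e and trace inequalities finish the proof.
\end{proof}

\subsection{Complex-elliptic operators}
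Until the end of Section~\ref{sec:approx}, $\A$ is a first-order complex-elliptic operator. Constants may depend on $\A$. Given $u\in\BV^\A(\R^n)$, we write
\[
\mu=|\A u|.
\]
The kernel of $\A$ is a finite-dimensional space of polynomials, and a Poincar\'e inequality holds \cite[Sections 2--3]{BDG}. That is, for every cube or ball $Q$ of size $\ell$ there is $a_Q\in\ker\A$ with
\begin{equation}\label{eq:P}
\int_Q|u-a_Q|\dd x\le C\ell\,\mu(Q).
\end{equation}
Let $S\subset R$ be cubes with $\ell(R)\le L\ell(S)$. Equivalence of norms on polynomials of bounded degree gives
\begin{equation}\label{eq:C}
\|a_S-a_R\|_{L^\infty(LR)}+\ell(R)\|\nabla(a_S-a_R)\|_{L^\infty(LR)}\le C_L\,\ell(R)^{1-n}\mu(R).
\end{equation}
Applying \eqref{eq:P} to small subcubes shows that bounded subsets of $\BV^\A(Q)$ are precompact in $L^1(Q)$.

\subsection{A telescoping lemma}
For a dyadic cube $Q$, let $\operatorname{ch}^m(3Q)$ be the family of $2^{mn}$ cubes obtained by bisecting $3Q$ a total of $m$ times. For a set function $\Psi$ put
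\[
\Delta_m\Psi(Q)=\sum_{S\in\operatorname{ch}^m(3Q)}\Psi(S)-\Psi(3Q).
\]

\begin{lemma}\label{lem:tele}
Let $\Psi$ be finitely subadditive, with $0\le\Psi\le\nu$ for a finite measure $\nu$. Then $\sum_Q\Delta_m\Psi(Q)\le3^nm\|\nu\|$, where the sum is over all dyadic cubes.
\end{lemma}

\begin{proof}
Bisect all the cubes $3Q$ with $\ell(Q)=2^{-k}$. This produces each cube $3Q'$ with $\ell(Q')=2^{-k-1}$ exactly once, as one checks directly in dimension one (compare \cite{LeN}). The numbers $b_k=\sum_{\ell(Q)=2^{-k}}\Psi(3Q)$ are therefore non-decreasing and bounded by $3^n\|\nu\|$. The sum in question is $\sum_k(b_{k+m}-b_k)$.
\end{proof}

\section{Projection theory for almost constant polars}

\subsection{Algebraic constructions}

\begin{lemma}\label{lem:dir}
There is $\gamma\in(0,1)$ with the following property. For every unit vector $P\in W$ there is $\theta_P\in\Sp$ such that
\[
|\Ab(\zeta)v-sP|\ge\gamma\big(|\zeta||v|+|s|\big)\qquad\text{for all }\zeta\in\pi_\theta,\ v\in V,\ s\in\R,
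\]
whenever $\theta$ belongs to $\Gamma_P:=\{\theta\in\Sp:|\theta-\theta_P|\le\gamma\}$.
\end{lemma}

\begin{proof}
The set of complex tensors $\zeta\otimes v$ with $\Ab(\zeta)v=P$ is an affine algebraic set. It is bounded, because complex-ellipticity gives $|\Ab(\zeta)v|\ge c|\zeta||v|$. Hence it is finite. So $P\in\im\Ab(\zeta)$ for only finitely many real directions $\zeta$. Choose $\theta$ orthogonal to none of them. Then $(v,s)\mapsto\Ab(\zeta)v-sP$ is injective for every unit $\zeta\in\pi_\theta$. The injectivity is uniform for $(P',\theta')$ near $(P,\theta)$. The claim follows by compactness of the unit sphere of $W$.
\end{proof}

In the rest of this section $P$ is a unit vector and
\[
h=\A u-P\mu .
\]

\subsection{Regularity of projections}

\begin{lemma}\label{lem:proj}
Suppose that $\mu(B_1)\le1$ and $|h|(B_1)\le\eps\le1$. Let $\theta\in\Gamma_P$, and let $\chi\ge0$ be smooth with support in the interior of $B_1$. There is a function $g\ge0$ on $\pi_\theta$, supported in $B_2$, such that
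\[
\|g\|_\infty+\operatorname{Lip}(g)\le C,\qquad \big\|(\pr_\theta)_\#(\chi\mu)-g\,\Hc^{n-1}\big\|\le C\sqrt\eps .
\]
The constant depends only on $\A$ and $\|\chi\|_{C^{n+2}}$.
\end{lemma}

\begin{proof}
By \eqref{eq:P} we may assume that $\int_{B_1}|u|\le C$. For a test function $\psi$ in $B_1$, the Leibniz rule gives
\[
\Ab(\zeta)\big(\mathrm i\,\widehat{\psi u}\big)-P\,\widehat{\psi\mu}=\widehat{\psi h}+\sum_jA_j\widehat{(\partial_j\psi)u}.
\]
For $\zeta\in\pi_\theta\setminus\{0\}$, Lemma~\ref{lem:dir} lets us solve for $\widehat{\psi\mu}$ and $\widehat{\psi u}$. Each is a multiplier applied to the right-hand side. The two multipliers are smooth and homogeneous of degrees $0$ and $-1$, with bounds uniform in $P$ and $\theta$.

Start from the formula for $\widehat{\chi\mu}$ and substitute the formula for $\widehat{\psi u}$ repeatedly. On $\pi_\theta\setminus\{0\}$ we obtain
\[
\widehat{\chi\mu}=\sum_{|\alpha|\le n+1}m_\alpha\,\widehat{(\partial^\alpha\chi)h}+\sum_{|\alpha|=n+2}m'_\alpha\,\widehat{(\partial^\alpha\chi)u},
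\]
where $m_\alpha$ has degree $-|\alpha|$ and $m_\alpha'$ has degree $-n-1$.

The restriction of $\hat\nu$ to $\pi_\theta$ is the Fourier transform of $(\pr_\theta)_\#\nu$. Put $\rho=(\pr_\theta)_\#(\chi\mu)$. Separating the low frequencies with a smooth cutoff and taking real parts, we get
\[
\rho=g_0+e,\qquad \|g_0\|_{C^1}\le C .
\]
Here $e$ is a finite sum of Mikhlin multipliers applied to measures of mass at most $C\eps$.

Let $e'$ be a mollification of $e$. The weak $(1,1)$ inequality gives $\Hc^{n-1}(\{|e'|>s\})\le C\eps/s$. Since $\rho\ge0$, we also have $e'\ge-C$. Therefore
\[
\int_{\pi_\theta\cap B_2}(e')^-\le\int_0^C\min\{C,C\eps/s\}\dd s\le C\sqrt\eps .
\]
Fix a cutoff $\psi$ on $\pi_\theta$ that equals $1$ on $B_1$ and is supported in $B_2$. As $|\hat e|\le C\eps$, we have $|\int\psi e'|\le C\eps$. Hence $\int\psi|e'|\le C\sqrt\eps$. Removing the mollification gives $\|\rho-\psi g_0\|\le C\sqrt\eps$. Take $g=(\psi g_0)^+$.
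\end{proof}

The first consequence is that the density can increase on only a small part of the mass.

\begin{lemma}\label{lem:tail}
There is a constant $C_1\ge10^{n-1}$ with the following property. Suppose that $\mu(B_r(x))\le\Lambda r^{n-1}$ and $|h|(B_r(x))\le\eps\Lambda r^{n-1}$, with $\eps\le1$. Then the set
\[
\{z\in B_{r/2}(x):\mu(B_s(z))>C_1\Lambda s^{n-1}\text{ for some }s\le r/4\}
\]
has $\mu$-measure at most $C\sqrt\eps\,\Lambda r^{n-1}$.
\end{lemma}

\begin{proof}
Rescale so that $x=0$ and $r=\Lambda=1$. Apply Lemma~\ref{lem:proj} with $\theta=\theta_P$ and $\chi=1$ on $B_{3/4}$, and write $(\pr_\theta)_\#(\chi\mu)=g+e$. If $C_1$ is large, the set in question projects into $E=\{Me>1\}$, where $M$ is the Hardy--Littlewood maximal operator on $\pi_\theta$. Since $\Hc^{n-1}(E)\le C\|e\|$, we get $(g+e)(E)\le C\|e\|\le C\sqrt\eps$.
\end{proof}

The second consequence is that many lines meet both of two heavy balls aligned with $\theta_P$. Put
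\[
\kappa=\gamma/100,\qquad \phi(s)=1-\mathrm e^{-s}.
\]
Let $\rho_{\theta,E}$ be the density of the absolutely continuous part of $(\pr_\theta)_\#(\mu\mres E)$. We choose it jointly Borel in $(\theta,y)$, as an upper limit of averages.

\begin{lemma}\label{lem:two}
Given $L,\lambda>0$, there are $\eps_0,c_0>0$ with the following property. Let $y-y'=\pm D\theta_P$ with $D>0$. Let $K=B_{3\kappa D}(y)$ and $K'=B_{3\kappa D}(y')$ lie in the interior of a ball $B$ of radius $2D$. Suppose that
\[
\mu(B)\le LD^{n-1},\qquad |h|(B)\le\eps_0LD^{n-1},
\]
and that $B_{2\kappa D}(y)$ and $B_{2\kappa D}(y')$ both have $\mu$-measure at least $\lambda(\kappa D)^{n-1}$. Then
\[
\int_{\Gamma_P}\int_{\pi_\theta}\phi(\rho_{\theta,K})\,\phi(\rho_{\theta,K'})\dd\Hc^{n-1}\dd\theta\ge c_0D^{n-1}.
\]
\end{lemma}

\begin{proof}
Replacing $u$ by $u(D\,\cdot)$, we may take $D=1$. Constants in this proof may depend on $L$. Let $\chi,\chi'$ be cutoffs supported in $K,K'$ and equal to $1$ on the two smaller balls. For small $s>0$ put
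\[
I(\theta)=s^{1-n}\iint\mathbf 1_{\{|\pr_\theta(x-x')|<s\}}\,\chi(x)\chi'(x')\dd\mu(x)\dd\mu(x').
\]
For $x\in K$ and $x'\in K'$, the direction of $x-x'$ is within $12\kappa$ of $\pm\theta_P$. So the set of $\theta\in\Gamma_P$ with $|\pr_\theta(x-x')|<s$ has measure at least $cs^{n-1}$. Hence $\int_{\Gamma_P}I\ge c\lambda^2$.

Fix $\theta\in\Gamma_P$, and let $g,g'$ be the bounded Lipschitz functions that Lemma~\ref{lem:proj} provides for $\chi,\chi'$. Then
\begin{align*}
I(\theta)&\le C\int gg'+Cs+Cs^{1-n}\sqrt{\eps_0},\\
\int\phi(\rho_{\theta,K})\phi(\rho_{\theta,K'})&\ge\int\phi(g)\phi(g')-C\sqrt{\eps_0}\ge c\int gg'-C\sqrt{\eps_0}.
\end{align*}
So the integral in the statement is at least $c\lambda^2-Cs-Cs^{1-n}\sqrt{\eps_0}$. Choose first $s$ and then $\eps_0$.
\end{proof}

\section{Analysis of flat cubes}

Fix $1<p\le2$. For a dyadic cube $Q$ put
\[
\Theta(Q)=\ell(Q)^{1-n}\mu(5Q),\qquad \Phi(Q)=\Theta(Q)^{p-1}\mu(5Q).
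\]

\begin{definition}
The cube $Q$ is \emph{$\eps$-flat} if $|\A u-P\mu|(3Q)\le\eps\,\mu(5Q)$ for some unit vector $P\in W$.
\end{definition}

\begin{proposition}\label{prop:flat}
There is $C_0=C_0(n)\ge2$ with the following property. For every $\vartheta\in(0,1)$ there are $\eps,C>0$ such that, for every $\delta>0$, each $\eps$-flat cube $Q$ has a finite partition $\mathcal F(Q)$ into smaller dyadic cubes satisfying:
\begin{enumerate}
\item[(a)] $\sum_{S\in\mathcal F(Q)}\mu(5S)\le C_0\,\mu(5Q)$;
\item[(b)] $\sum_{S\in\mathcal F(Q),\,\ell(S)>\delta}\Phi(S)\le\vartheta\,\Phi(Q)$;
\item[(c)] the function $v_Q=\sum_{S\in\mathcal F(Q)}\mathbf 1_S(a_S-a_Q)$ obeys
\[
\|Dv_Q\|\le C\mu(5Q),\qquad \|D(|v_Q|^{p-1}v_Q)\|\le C\Phi(Q).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
The case $\mu(5Q)=0$ is trivial. So we may assume that $Q=[0,1)^n$, $\mu(5Q)=1$ and $a_Q=0$. Put $h=\A u-P\mu$ and $r_0=1/4$. We shall choose a small $\lambda>0$, then a small $\eps_1>0$, and take $\eps=\eps_1^2$. In Steps 1 and 2 the constants do not depend on $\lambda$ or $\eps_1$.

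\medskip
\emph{Step 1. A good set.} Let $G_1$ be the set of $z\in2Q$ such that
\begin{equation}\label{eq:G1}
|h|(B_r(z))\le\eps_1\mu(B_r(z))\qquad\text{for all }r\le r_0 .
\end{equation}
By Besicovitch's covering theorem, $\mu(2Q\setminus G_1)\le C\eps_1$. For $\Lambda>0$, let $Z_\Lambda$ be the set of $z\in G_1$ for which there are $s<r\le r_0$ with
\[
\mu(B_r(z))\le\Lambda r^{n-1},\qquad \mu(B_s(z))>C_1\Lambda s^{n-1}.
\]
We claim that $Z_\Lambda$ has outer $\mu$-measure at most $C\sqrt{\eps_1}$.

Given $z\in Z_\Lambda$ and such an $s$, let $r_z$ be the smallest $r>s$ with $\mu(B_r(z))\le\Lambda r^{n-1}$. Since $C_1\ge10^{n-1}$, we have $s<r_z/10$. Minimality then gives $\mu(B_{r_z/10}(z))>\Lambda(r_z/10)^{n-1}$. By Vitali's lemma there are disjoint balls $B_{r_i/10}(z_i)$, with $r_i=r_{z_i}$, such that each $z\in Z_\Lambda$ lies in some $B_{r_i/2}(z_i)$ with $r_z\le2r_i$. In particular $s\le r_i/4$. Lemma~\ref{lem:tail} applies to $B_{r_i}(z_i)$, by \eqref{eq:G1}. It bounds the outer measure of $Z_\Lambda$ by
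\[
C\sqrt{\eps_1}\sum_i\Lambda r_i^{n-1}\le C\sqrt{\eps_1}\sum_i\mu(B_{r_i/10}(z_i))\le C\sqrt{\eps_1}.
\]

Let $G=G_1\setminus(Z_\lambda\cup Z_{\Lambda_0})$, where $\Lambda_0=r_0^{1-n}$. Then $2Q\setminus G$ has outer measure at most $C\sqrt{\eps_1}$. For $z\in G$ define
\[
r(z)=\sup\{r\le r_0:\mu(B_r(z))\le\lambda r^{n-1}\},\qquad\sup\emptyset=0 .
\]
Every $z\in G$ satisfies
\begin{align}
\mu(B_r(z))&\le Cr^{n-1}&&\text{for }r\le r_0,\label{eq:G2}\\
\mu(B_r(z))&>\lambda r^{n-1}&&\text{for }r(z)<r\le r_0,\label{eq:G3}\\
\mu(B_r(z))&\le C_1\lambda r^{n-1}&&\text{for }r<r(z).\label{eq:G4}
\end{align}

\medskip
\emph{Step 2. The partition, and proof of (a) and (b).} Define the $1$-Lipschitz function
\[
d(x)=\min\big\{r_0,\max\{\delta,d_0(x)\}\big\},\qquad d_0(x)=\inf_{z\in G}\big(|x-z|+r(z)\big).
\]
The \emph{Whitney cubes} are the maximal dyadic cubes $S$ with $20\sqrt n\,\ell(S)\le\inf_Sd$. They partition $\R^n$, and
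\[
20\sqrt n\,\ell(S)\le d\le42\sqrt n\,\ell(S)\ \text{ on }S,\qquad 18\sqrt n\,\ell(S)\le d\le44\sqrt n\,\ell(S)\ \text{ on }5S .
\]
So touching Whitney cubes have comparable sides, and the cubes $5S$ have overlap bounded by some $C_0(n)\ge2$. Let $\mathcal W$ be the family of Whitney cubes within distance $1/4$ of $Q$. They satisfy $5S\subset2Q$. Let $\mathcal F(Q)$ consist of those contained in $Q$. Then (a) holds.

Next we note that
\begin{equation}\label{eq:D}
\mu(B_r(x)\cap5Q)\le Cr^{n-1}\qquad\text{whenever }r\ge d(x).
\end{equation}
This is clear if $r\ge r_0/4$. Otherwise $d_0(x)\le r$, so some $z\in G$ is within $2r$ of $x$, and \eqref{eq:G2} applies. In particular $\Theta(S)\le C$ for all $S\in\mathcal W$.

Let $S\in\mathcal F(Q)$ have $\ell(S)>\delta$, and suppose that $5S$ contains a point $z\in G$. Then $d(z)>\delta$, so $r(z)\ge d_0(z)\ge d(z)\ge18\sqrt n\,\ell(S)$. By \eqref{eq:G4}, $\Theta(S)\le C\lambda$. For the other cubes of side larger than $\delta$ we have $5S\subset2Q\setminus G$. Hence
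\[
\sum_{S\in\mathcal F(Q),\,\ell(S)>\delta}\Phi(S)\le C\lambda^{p-1}+C\sqrt{\eps_1}.
\]
We fix $\lambda$ so that the first term is at most $\vartheta/2$. Then (b) holds for small $\eps_1$. From now on, constants may depend on $\lambda$.

\medskip
\emph{Step 3. Free and blocked cubes.} Put $M=84\sqrt n/\kappa$, and let $\ell_1\le r_0/(4M)$ be a small constant. Let $S\in\mathcal W$ have centre $x_S$ and side $\ell$. Call $S$ \emph{free} if $\ell\le\ell_1$ and, for one choice of sign, the segment $[x_S,x_S\pm M\ell\theta_P]$ satisfies
\[
d\ge\kappa\ell\ \text{ on the segment},\qquad d\ge84\sqrt n\,\ell\ \text{ at its far endpoint}.
\]
Otherwise call $S$ \emph{blocked}. We claim that, for all $x\in Q$ and $r>0$,
\begin{equation}\label{eq:pack}
\sum_{S\in\mathcal W,\ S\subset B_r(x)}\mu(5S)\ +\sum_{\substack{S\subset B_r(x)\\ S\text{ blocked}}}\ell(S)^{n-1}\le Cr^{n-1}.
\end{equation}
We may assume that $B_r(x)$ contains a Whitney cube, so that $d(x)\le Cr$. Let $U=B_{C'r}(x)\cap5Q$, where $C'$ is a large constant. By \eqref{eq:D}, $\mu(U)\le Cr^{n-1}$, which bounds the first sum. The cubes of side larger than $\ell_1$ contribute at most $\ell_1^{-1}|U|\le Cr^{n-1}$ to the second sum.

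Let $S\subset B_r(x)$ be blocked, with $\ell\le\ell_1$. We find points $y,y'$ of the line $x_S+\R\theta_P$, within $M\ell$ of $x_S$, such that
\begin{equation}\label{eq:pair}
D:=|y-y'|\ge2\ell,\qquad d(y)<\kappa D,\qquad d(y')<\kappa D .
\end{equation}
If $d<84\sqrt n\,\ell$ at one of the points $x_S\pm M\ell\theta_P$, take that point and $x_S$. Otherwise each of the two segments contains a point where $d<\kappa\ell$. These points are at distance at least $\ell$ from $x_S$, because $d(x_S)\ge20\sqrt n\,\ell$. Take them as $y$ and $y'$.

By \eqref{eq:pair}, there is $z\in G$ with $|z-y|+r(z)<\kappa D$. So \eqref{eq:G3} gives $\mu(B_{2\kappa D}(y))\ge\lambda(\kappa D)^{n-1}$, and the same bound holds at $y'$. Since $2D\le r_0$, both \eqref{eq:G1} and \eqref{eq:G2} apply to $B_{2D}(z)$. Thus Lemma~\ref{lem:two} applies once $\eps_1$ is small enough. This fixes $\eps_1$.

Consider the subadditive set function
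\[
\Psi(E)=\int_{\Gamma_P}\int_{\pi_\theta}\phi(\rho_{\theta,E\cap U})\dd\Hc^{n-1}\dd\theta\le C\mu(E\cap U).
\]
Let $\hat S$ be the dyadic ancestor of $S$ with side in $[2M\ell,4M\ell)$. The balls $K,K'$ of Lemma~\ref{lem:two} lie in $3\hat S\cap U$, and their distance is at least $\ell$. For a suitable constant $m_1$, no cube of $\operatorname{ch}^{m_1}(3\hat S)$ meets both of them. The function $\phi$ is increasing and subadditive, and
\[
\phi(a)+\phi(a')-\phi(a+a')=\phi(a)\phi(a').
\]
Group the cubes meeting $K$, the cubes meeting $K'$, and the rest. This gives
\[
\Delta_{m_1}\Psi(\hat S)\ge\int_{\Gamma_P}\int_{\pi_\theta}\phi(\rho_{\theta,K})\phi(\rho_{\theta,K'})\ge c_0\,\ell^{n-1}.
\]
Each $\hat S$ arises from boundedly many $S$. So Lemma~\ref{lem:tele} bounds the rest of the second sum by $C\mu(U)$. This proves \eqref{eq:pack}.

\medskip
\emph{Step 4. Comparison of the polynomials.} Put $L=2M+6\sqrt n$. Let $S,S'\in\mathcal W$ touch, with $\ell(S')\le\ell(S)$. Both lie in $5S$, so \eqref{eq:C} gives, for each fixed $L'$,
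\begin{equation}\label{eq:T}
\|a_S-a_{S'}\|_{L^\infty(L'S)}+\ell(S)\|\nabla(a_S-a_{S'})\|_{L^\infty(L'S)}\le C_{L'}\Theta(S)\le C_{L'}.
\end{equation}
Next apply \eqref{eq:C} and \eqref{eq:D} to the cubes $S,2S,4S,\dots$ of side at most $1$. Then compare the last of them with $5Q$, and $5Q$ with $Q$. Summing a geometric series, we get
\begin{equation}\label{eq:crude}
\|\nabla a_S\|_{L^\infty(LS)}\le C/\ell(S)\qquad\text{for all }S\in\mathcal W.
\end{equation}

For a free cube $S$, fix an admissible segment, and let $S^+$ be the Whitney cube containing its far endpoint. Then $2\ell(S)\le\ell(S^+)\le C\ell(S)$. The segment meets boundedly many Whitney cubes $S'$, all of side comparable to $\ell(S)$. Let $\beta(S)$ be the sum of $\mu(5S')$ over these cubes. Chaining \eqref{eq:T} along the segment gives
\begin{equation}\label{eq:free}
\|\nabla(a_S-a_{S^+})\|_{L^\infty(LS)}\le C\ell(S)^{-n}\beta(S).
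\end{equation}
Each $S'$ contributes to $\beta(S)$ for boundedly many $S$. We use \eqref{eq:free} only along sequences $S,S^+,S^{++},\dots$ that start in $Q$. Their sides grow geometrically. So, for small $\ell_1$, all the cubes involved belong to $\mathcal W$.

\medskip
\emph{Step 5. Proof of (c).} Write $v=v_Q$. By \eqref{eq:P}, $\int_Q|v|\le C$. By Lemma~\ref{lem:morrey}, it suffices to show that $|Dv|(B\cap\operatorname{int}Q)\le Cr^{n-1}$ for every ball $B=B_r(x)$ with $x\in Q$ and $r\le1$.

We begin with the jumps. Boundedly many Whitney cubes of side at least $r$ meet $B$. By \eqref{eq:T}, their faces contribute at most $Cr^{n-1}$. The other faces contribute at most $C\sum\mu(5S)$, where the sum is over cubes $S\in\mathcal W$ inside $B_{Cr}(x)$. By \eqref{eq:pack} this is at most $Cr^{n-1}$.

We turn to the gradient. Let $S_0\in\mathcal F(Q)$ meet $B$. Put $S_{i+1}=S_i^+$, and stop at the first cube that is blocked or has side at least $r$. Since the sides grow geometrically, $S_0\subset LS_i$ for all $i$. Apply \eqref{eq:free} at each step and \eqref{eq:crude} to the last cube. On $B\cap Q$ we obtain
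\[
|\nabla v|\le\frac Cr+C\sum_{S\text{ free}}\frac{\beta(S)}{\ell(S)^n}\mathbf 1_{LS}+C\sum_{S\text{ blocked}}\frac{1}{\ell(S)}\mathbf 1_{LS}.
\]
The sums run over the cubes of side less than $r$ that occur in these sequences. Such cubes, and the cubes meeting their segments, lie in $B_{Cr}(x)$. Integrating and using \eqref{eq:pack}, we get $\int_{B\cap Q}|\nabla v|\le Cr^{n-1}$.
\end{proof}

\section{Proof of the approximation theorem}\label{sec:approx}

It suffices to treat $1<p\le2$. Fix $\sigma>0$ and put $\vartheta=C_0^{-p/\sigma}$. Let $\eps$ be given by Proposition~\ref{prop:flat}. From now on \emph{flat} means $\eps$-flat, and $\tau=\eps^2/4$.

For $t\ge1$ and $\delta\in(0,1)$, define a seminorm on $L^1(\R^n;V)$ by
\[
\Nc(g)=\inf\big\{t^{-\sigma}\|v\|_{\BV}+t\,[w]_p+\delta^{-1}\|e\|_{L^1}:\ g=v+w+e\big\}.
\]
All constants below are independent of $t$ and $\delta$. Clearly $\Nc(g)\le\|g\|_{\BV}$ and $\Nc(g)\le\delta^{-1}\|g\|_{L^1}$. For cutoffs $\chi$ as in Lemma~\ref{lem:X}(c) we have
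\begin{equation}\label{eq:cut}
\Nc(\chi g)\le C\Nc(g).
\end{equation}
For the $\BV$-term this follows from $\|v\otimes\nabla\chi\|_{L^1}\le\|\nabla\chi\|_{L^n}\|v\|_{L^{n/(n-1)}}$ and Sobolev's inequality.

\subsection{Oscillating cubes}
Given an integer $m$, call a dyadic cube $Q$ \emph{oscillating} if
\[
\sum_{S\in\operatorname{ch}^m(3Q)}\big(\mu(S)-|\A u(S)|\big)>\tau\,\mu(5Q).
\]
On such a cube, mollification lowers the mass of $\A u$.

\begin{lemma}\label{lem:improve}
There are $m$ and $C$ with the following property. Let $Q$ be oscillating, with $\ell(Q)\le1$, and put $w=u-a_{5Q}$. There are a cutoff $\chi$, supported in $4Q$ and obtained from a fixed one by translation and dilation, and a mollifier $\eta$, such that $\varphi=\chi(w-w*\eta)$ satisfies
\begin{gather*}
\|\A(u-\varphi)\|\le\|\A u\|-\tfrac\tau2\mu(5Q),\\
\|\varphi\|_{\BV^\A}+\|\chi\,(w*\eta)\|_{\BV}\le C\mu(5Q).
\end{gather*}
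\end{lemma}

\begin{proof}
By scaling we may take $\ell(Q)=1$ and $\mu(5Q)=1$. Write $f=\A u$. Let $\mathbf 1_{3Q}\le\chi\le\mathbf 1_{4Q}$, and let $\eta$ be a standard mollifier of radius $s<1/4$. Then
\[
\A(u-\varphi)=(1-\chi)f+\chi\,(f*\eta)-\Ab(\nabla\chi)(w-w*\eta).
\]
By \eqref{eq:P} and compactness, the last term has $L^1$-norm at most $\omega(s)$. Here $\omega(s)\to0$ as $s\to0$, and $\omega$ does not depend on $u$.

Extend $\operatorname{ch}^m(3Q)$ to a grid of cubes $S$, and put $\chi_S=\inf_S\chi$. In $f*\eta$, replace $f\mres S$ by the mass $f(S)$ placed at the centre of $S$. For $2^{-m}$ small compared with $s$, this gives
\[
\int\chi\,|f*\eta|\le\sum_S\chi_S|f(S)|+C\big(s+2^{-m}/s\big).
\]
Also $\int\chi\dd\mu\ge\sum_S\chi_S\mu(S)$. Therefore
\[
\|\A u\|-\|\A(u-\varphi)\|\ge\sum_S\chi_S\big(\mu(S)-|f(S)|\big)-\omega(s)-C\big(s+2^{-m}/s\big).
\]
All terms of the sum are non-negative, and $\chi_S=1$ for $S\subset3Q$. So the sum exceeds $\tau$. Choose first $s$ and then $m$ so that the errors are at most $\tau/2$. The second estimate follows from \eqref{eq:P}.
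\end{proof}

We fix this value of $m$.

\subsection{The estimate in the absence of oscillations}

\begin{lemma}\label{lem:local}
Let $Q_0$ be a dyadic cube with $\ell(Q_0)\le1$. Suppose that no dyadic cube $Q\subset Q_0$ with $\ell(Q)>\delta$ is oscillating. Then
\[
\Nc\big(\mathbf 1_{Q_0}(u-a_{Q_0})\big)\le C\mu(5Q_0).
\]
\end{lemma}

\begin{proof}
\emph{Step 1. Non-flat cubes.} Let $Q\subset Q_0$ be a non-flat cube with $\ell(Q)>\delta$. Choose a unit vector $P$ with $\langle P,\A u(3Q)\rangle=|\A u(3Q)|$. By the Cauchy--Schwarz inequality,
\[
\eps^2\mu(5Q)^2<|\A u-P\mu|(3Q)^2\le2\mu(3Q)\big(\mu(3Q)-|\A u(3Q)|\big).
\]
So $\mu(3Q)-|\A u(3Q)|\ge2\tau\mu(5Q)$. As $Q$ is not oscillating, it follows that $\Delta_m\Psi(Q)\ge\tau\mu(5Q)$ for $\Psi(E)=|\A u(E\cap3Q_0)|$. Lemma~\ref{lem:tele} gives
\begin{equation}\label{eq:nonflat}
\sum_{\substack{Q\subset Q_0,\ \ell(Q)>\delta\\ Q\text{ not flat}}}\mu(5Q)\le C\mu(5Q_0).
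\end{equation}

\emph{Step 2. The decomposition.} Starting from $Q_0$, subdivide every cube $Q$ with $\ell(Q)>\delta$. If $Q$ is flat, use the partition $\mathcal F(Q)$ of Proposition~\ref{prop:flat}. If not, let $\mathcal F(Q)$ consist of its $2^n$ children. In both cases put $v_Q=\sum_{S\in\mathcal F(Q)}\mathbf 1_S(a_S-a_Q)$. The process is finite, and
\[
\mathbf 1_{Q_0}(u-a_{Q_0})=\sum_{Q\text{ subdivided}}v_Q+\sum_{S\text{ final}}\mathbf 1_S(u-a_S).
\]
By \eqref{eq:P}, the last sum has $L^1$-norm at most $C\delta\mu(Q_0)$. For non-flat $Q$, \eqref{eq:C} gives $\|v_Q\|_{\BV}\le C\mu(5Q)$. By \eqref{eq:nonflat}, these two kinds of terms contribute at most $C\mu(5Q_0)$ to $\Nc$.

\emph{Step 3. Flat cubes.} Call $R$ a \emph{root} if it is flat, it is subdivided, and it is either $Q_0$ or a child of a non-flat subdivided cube. By \eqref{eq:nonflat},
\[
\sum_{R\text{ root}}\mu(5R)\le C\mu(5Q_0).
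\]
Put $\mathcal G_0(R)=\{R\}$. Let $\mathcal G_{i+1}(R)$ consist of the flat cubes of side larger than $\delta$ that belong to $\mathcal F(Q)$ for some $Q\in\mathcal G_i(R)$. Each flat subdivided cube lies in exactly one family $\mathcal G_i(R)$, and each family is disjoint.

Put $v_{R,i}=\sum_{Q\in\mathcal G_i(R)}v_Q$. Proposition~\ref{prop:flat} gives
\[
\|v_{R,i}\|_{\BV}\le C\,C_0^i\,\mu(5R),\qquad \big\|D(|v_{R,i}|^{p-1}v_{R,i})\big\|\le C\vartheta^i\Phi(R).
\]
By Lemma~\ref{lem:X}(b) and the choice of $\vartheta$, the second bound implies $[v_{R,i}]_p\le C\,C_0^{-i/\sigma}\mu(5R)$. Hence, with $x_i=t^{-\sigma}C_0^i$,
\[
\sum_i\Nc(v_{R,i})\le C\mu(5R)\sum_i\min\{x_i,x_i^{-1/\sigma}\}\le C\mu(5R).
\]
Summing over the roots finishes the proof.
\end{proof}

\subsection{Removal of oscillations}

\begin{proof}[Proof of Theorem~\ref{thm:approx}]
Equip $\BV^\A(\R^n)$ with the complete norm $\|g\|_*=\|g\|_{\BV^\A}+\Nc(g)$. Let $L$ be a large constant. Apply Ekeland's principle \cite{Ek} to the continuous non-negative functional $F(g)=L\|\A g\|$. It provides $u_*\in\BV^\A(\R^n)$ such that
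\begin{gather}
\|u-u_*\|_*\le F(u)-F(u_*),\label{eq:E1}\\
F(u_*)-F(u_*-\varphi)\le\|\varphi\|_*\qquad\text{for all }\varphi\in\BV^\A(\R^n).\label{eq:E2}
\end{gather}
In the rest of the proof, $\mu$, $a_Q$ and oscillating cubes refer to $u_*$.

We claim that no cube with $\delta<\ell(Q)\le1$ is oscillating. Otherwise choose one of smallest side, and let $w$, $\chi$, $\eta$, $\varphi$ be as in Lemma~\ref{lem:improve}. Divide $4Q$ into dyadic cubes $Q'$ of side $\ell(Q)/4$, so that $5Q'\subset5Q$. By minimality, Lemma~\ref{lem:local} applies to each $Q'$. Together with \eqref{eq:C}, it gives
\[
\Nc(\mathbf 1_{4Q}w)\le\sum_{Q'}\Nc\big(\mathbf 1_{Q'}(u_*-a_{Q'})\big)+\sum_{Q'}\|\mathbf 1_{Q'}(a_{Q'}-a_{5Q})\|_{\BV}\le C\mu(5Q).
\]
By \eqref{eq:cut} and Lemma~\ref{lem:improve}, we get $\|\varphi\|_*\le C\mu(5Q)$, with $C$ independent of $L$. Now \eqref{eq:E2} yields
\[
\tfrac12L\tau\,\mu(5Q)\le C\mu(5Q).
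\]
An oscillating cube has $\mu(5Q)>0$. So this is impossible if $L>2C/\tau$, and the claim follows.

Thus Lemma~\ref{lem:local} applies to every unit dyadic cube $Q$. Moreover $\|\mathbf 1_Qa_Q\|_{\BV}\le C\|u_*\|_{L^1(Q)}+C\mu(Q)$. Since $\Nc$ is continuous on $L^1$, we may sum over these cubes to obtain $\Nc(u_*)\le C\|u_*\|_{\BV^\A}$. With \eqref{eq:E1}, this gives
\[
\Nc(u)\le C\|u\|_{\BV^\A}.
\]

Finally fix $t$ and let $\delta\to0$. We obtain decompositions $u=v_\delta+w_\delta+e_\delta$ with
\[
\|v_\delta\|_{\BV}\le Ct^\sigma\|u\|_{\BV^\A},\qquad [w_\delta]_p\le Ct^{-1}\|u\|_{\BV^\A},\qquad \|e_\delta\|_{L^1}\to0 .
\]
Along a subsequence, $v_\delta\to v$ and $w_\delta\to u-v$ in $L^1_{\rm loc}$. Lower semicontinuity gives the theorem.
\end{proof}

\section{Proof of the slicing and fine properties statements}

\begin{proof}[Proof of Theorem~\ref{thm:slice}]
Assume (1). Theorem~\ref{thm:approx} with $t=1$ and Lemma~\ref{lem:X}(a) give $[u]_p\le C\|u\|_{\BV^\A}$. Apply this to $u(R\,\cdot)$. We get $[u]_p\le C\|\A u\|+CR^{-1}\|u\|_{L^1}$, and we let $R\to\infty$.

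Assume (2). For $u\in C_c^\infty(\R^n;V)$ and a hyperplane $\Sigma$ with normal $\xi$,
\[
\int_\Sigma|u|\dd\Hc^{n-1}\le\int_{\pi_\xi}\sup|u_y^\xi|\dd y\le[u]_p\le C\|\A u\|_{L^1}.
\]
By \cite[Theorem 1.4]{GRV}, a first-order operator that satisfies this trace inequality on every hyperplane is complex-elliptic.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:struct}]
By Theorem~\ref{thm:approx} there are $v_j\in\BV(\R^n;V)$ with $[u-v_j]_2\le4^{-j}$. The functions $g_j(y)=\|(u-v_j)_y^\xi\|_\infty$ then satisfy $\int_{\pi_\xi}g_j\le4^{-j}$. By the weak $(1,1)$ inequality and the Borel--Cantelli lemma, $g_j(y)\to0$ and $Mg_j(y)\to0$ for almost every $y$. For every $x\in y+\R\xi$ and every $r>0$, Fubini's theorem gives
\begin{equation}\label{eq:unif}
r^{-n}\int_{B_r(x)}|u-v_j|\le C\,Mg_j(y).
\end{equation}

Statements (i) and (ii) hold for each $v_j$ and almost every $y$, by \cite[Theorem 3.108]{AFP}. The normals of $J_{v_i}$ and $J_{v_j}$ agree up to sign $\Hc^{n-1}$-almost everywhere on their intersection. Also, $\Hc^{n-1}$-null sets have null projections. So for almost every $y$ the following holds at every point $x=y+t\xi$. There is a unit vector $\nu$ with $\langle\nu,\xi\rangle>0$ such that every $v_j$ has the approximate limits $(v_j)_y^\xi(t\pm)$ on the two half-balls at $x$ determined by $\nu$. If $x$ lies in no $J_{v_j}$, take $\nu=\xi$.

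Since $g_j(y)\to0$, these limits converge to $u_y^\xi(t\pm)$. By \eqref{eq:unif}, $u$ has the approximate limits $u_y^\xi(t\pm)$ on the same half-balls. If they are equal, $x$ is a Lebesgue point of $u$. Otherwise $x\in J_u$, with normal $\nu$. This proves (i) and (ii).

By \cite{AS}, $J_u$ is countably $\Hc^{n-1}$-rectifiable with normal $\nu_u$, and $\A u\mres J_u=\Ab(\nu_u)[u^+-u^-]\,\Hc^{n-1}\mres J_u$. In particular, $u^+-u^-$ is integrable on $J_u$. The remaining assertions follow from (i), (ii) and the area formula for $\pr_\xi$ on $J_u$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:fine}]
Let $E=S_u\setminus J_u$. By Theorem~\ref{thm:struct}(i), $\pr_\theta(E)$ is $\Hc^{n-1}$-null for every $\theta$. Put $\mu=|\A v|$, and suppose that $\mu(E)>0$. Choose a $\mu$-density point $z$ of $E$ that is a Lebesgue point of the polar of $\A v$, with value $P$. We may also require that $\mu(B_r(z))\le2^{n+1}\mu(B_{r/2}(z))$ along a sequence $r\to0$, since this holds $\mu$-almost everywhere.

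Rescale $B_r(z)$ to $B_1$, with unit mass. Apply Lemma~\ref{lem:proj} with $\theta=\theta_P$ and $\chi=1$ on $B_{1/2}$. Along the sequence we have $\eps\to0$, and the lemma gives
\[
\mu(E\cap B_{r/2}(z))\le C\sqrt\eps\,\mu(B_r(z)).
\]
This contradicts the choice of $z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:k}]
We use the linearization from \cite{AR1,AS}. Write $\A u=\bar A(\nabla^ku)$ with $\bar A$ linear. On fields $U$ of symmetric $V$-valued $(k-1)$-tensors, define the first-order operator
\[
d\A\,U=\big(\bar A(\operatorname{sym}DU),\ DU-\operatorname{sym}DU\big).
\]
Suppose that its symbol at $\zeta\in\C^n\setminus\{0\}$ annihilates $T$. Then $T\otimes\zeta$ is symmetric, so $T=v\otimes\zeta^{\otimes(k-1)}$ for some $v$. It follows that $\Ab^k(\zeta)v=0$, and so $T=0$. Thus $d\A$ is complex-elliptic. Since $d\A(\nabla^{k-1}u)=(\A u,0)$, the first-order theorems apply to $U=\nabla^{k-1}u$.
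\end{proof}

\section{Applications}

\subsection{Functions of bounded deformation}
The symmetric gradient $E$ is complex-elliptic. So for $u\in\BD(\R^n)$ and every $\xi$, the transversal coordinates of almost every section have finite $p$-variation for all $p>1$. They are discontinuous only on $J_u$. The longitudinal theory of \cite{BC,ACD} gives neither statement.

\subsection{The deviatoric operator}
For $n\ge3$, the operator $Eu-\frac1n(\operatorname{div}u)\operatorname{id}$ is complex-elliptic. None of its coordinates has the form $\partial_\xi\langle e,u\rangle$ with $\xi,e\neq0$; see \cite{AR1}. Theorems~\ref{thm:slice}--\ref{thm:struct} nevertheless apply in full.

\subsection{Pure derivatives}
Let $u\in W^{k-1,1}(\R^n)$, and suppose that $\partial_1^ku,\dots,\partial_n^ku$ are finite measures. By Theorem~\ref{thm:k}, all derivatives of $u$ of order $k-1$, mixed ones included, have finite $p$-variation on almost every line in every direction.

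\subsection{Slicing along curves}\label{sec:curves}
The proof of Theorem~\ref{thm:approx} uses the seminorm $[\,\cdot\,]_p$ only through Lemma~\ref{lem:X}. Fix $L\ge1$. That lemma holds, with the same proof and constants depending on $L$, for the seminorm
\[
\sup\big\{[u\circ T]_p:\ T\text{ an $L$-bi-Lipschitz homeomorphism of }\R^n\big\}.
\]
Hence $[u\circ T]_p\le C(\A,p,L)\|\A u\|$ for every first-order complex-elliptic $\A$ and every such $T$. This holds although $u\circ T$ need not belong to $\BV^\A(\R^n)$.

\section{Counterexamples at the endpoints}

By Ornstein's theorem \cite{Or,KK}, the estimate $\|Du\|_{L^1}\le C\|\A u\|_{L^1}$ holds on $C_c^\infty$ only if $D=B\circ\A$ for a linear map $B$. Suppose that there is no such $B$.

Then Theorem~\ref{thm:slice}(2) fails for $p=1$, since $\|Du\|\le n[u]_1$. Theorem~\ref{thm:approx} fails for $\sigma=0$: letting $t\to\infty$ would give $\|Du\|\le C\|u\|_{\BV^\A}$, and rescaling would remove the term $\|u\|_{L^1}$. So the ranges $p>1$ and $\sigma>0$ are optimal. We do not determine the best modulus of variation between $p=1$ and the powers $p>1$.

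\begin{thebibliography}{99}

\bibitem{ACD} L.~Ambrosio, A.~Coscia and G.~Dal Maso, \emph{Fine properties of functions with bounded deformation}, Arch. Rational Mech. Anal. \textbf{139} (1997), 201--238.

\bibitem{AFP} L.~Ambrosio, N.~Fusco and D.~Pallara, \emph{Functions of bounded variation and free discontinuity problems}, Oxford University Press, 2000.

\bibitem{AR1} A.~Arroyo-Rabasa, \emph{Slicing and fine properties for functions with bounded $\A$-variation}, arXiv:2009.13513.

\bibitem{AR2} A.~Arroyo-Rabasa, \emph{Complex-ellipticity, dimensional estimates and plane wave rigidity in $BV^{\mathbb A}$}, arXiv:2606.12061.

\bibitem{ADHR} A.~Arroyo-Rabasa, G.~De Philippis, J.~Hirsch and F.~Rindler, \emph{Dimensional estimates and rectifiability for measures satisfying linear PDE constraints}, Geom. Funct. Anal. \textbf{29} (2019), 639--658.

\bibitem{AS} A.~Arroyo-Rabasa and A.~Skorobogatova, \emph{A look into some of the fine properties of functions with bounded $\A$-variation}, ESAIM Control Optim. Calc. Var. \textbf{31} (2025), Paper 50.

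\bibitem{ASW} R.~Ayoush, D.~Stolyarov and M.~Wojciechowski, \emph{Sobolev martingales}, Rev. Mat. Iberoam. \textbf{37} (2021), 1225--1246.

\bibitem{BC} G.~Bellettini and A.~Coscia, \emph{Una caratterizzazione dello spazio $BD(\Omega)$ per sezioni unidimensionali}, Seminario di Analisi Matematica, Univ. Bologna (1992--93).

\bibitem{BDG} D.~Breit, L.~Diening and F.~Gmeineder, \emph{On the trace operator for functions of bounded $\mathbb A$-variation}, Anal. PDE \textbf{13} (2020), 559--594.

\bibitem{CT} A.~Chang and X.~Tolsa, \emph{Analytic capacity and projections}, J. Eur. Math. Soc. \textbf{22} (2020), 4121--4159.

\bibitem{CKN} J.~Cheeger, B.~Kleiner and A.~Naor, \emph{Compression bounds for Lipschitz maps from the Heisenberg group to $L_1$}, Acta Math. \textbf{207} (2011), 291--373.

\bibitem{DPR} G.~De Philippis and F.~Rindler, \emph{On the structure of $\A$-free measures and applications}, Ann. of Math. (2) \textbf{184} (2016), 1017--1039.

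\bibitem{Ek} I.~Ekeland, \emph{On the variational principle}, J. Math. Anal. Appl. \textbf{47} (1974), 324--353.

\bibitem{Ga} J.~B.~Garnett, \emph{Bounded analytic functions}, Academic Press, 1981.

\bibitem{GRV} F.~Gmeineder, B.~Rai\c t\u a and J.~Van Schaftingen, \emph{On limiting trace inequalities for vectorial differential operators}, Indiana Univ. Math. J. \textbf{70} (2021), 2133--2176; arXiv:1903.08633.

\bibitem{KK} B.~Kirchheim and J.~Kristensen, \emph{On rank one convex functions that are homogeneous of degree one}, Arch. Ration. Mech. Anal. \textbf{221} (2016), 527--558.

\bibitem{LN} P.~Lahti and Q.-H.~Nguyen, \emph{Functions of bounded variation are not dense in the strong BD norm}, arXiv:2610.21343.

\bibitem{LeN} A.~K.~Lerner and F.~Nazarov, \emph{Intuitive dyadic calculus: the basics}, Expo. Math. \textbf{37} (2019), 225--265.

\bibitem{MO} H.~Martikainen and T.~Orponen, \emph{Characterising the big pieces of Lipschitz graphs property using projections}, J. Eur. Math. Soc. \textbf{20} (2018), 1055--1073.

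\bibitem{MZ} N.~G.~Meyers and W.~P.~Ziemer, \emph{Integral inequalities of Poincar\'e and Wirtinger type for BV functions}, Amer. J. Math. \textbf{99} (1977), 1345--1360.

\bibitem{Or} D.~Ornstein, \emph{A non-inequality for differential operators in the $L_1$ norm}, Arch. Rational Mech. Anal. \textbf{11} (1962), 40--49.

\bibitem{St} D.~Stolyarov, \emph{Trace inequalities for Sobolev martingales}, arXiv:2211.13456.

\end{thebibliography}

\end{document}
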